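\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\title{The Noether line for fourfolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{op}[thm]{Open Problem}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
Let $V$ be a complex nonsingular projective 4-fold of general type with $p_g(V)\geq 800$. We prove that
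$\Vol(V)\geq \frac{3113}{38700}\,p_g(V)-\frac{7207}{38700}$, and that equality is attained for infinitely many values of $p_g$. One case is left open: that of a canonical pencil of 3-folds which have $\chi(\OO)>0$, volume below $\frac1{12}$ and a canonical divisor that is not log canonical. We know no such 3-fold. The proof rests on a slope inequality that holds in every dimension.
\end{abstract}
\maketitle

\section{\bf Introduction}

Noether's inequality says that $K^2\geq 2p_g-4$ on a minimal surface of general type. M. Chen and Z. Jiang \cite{CJ} showed that some inequality $\Vol\geq a_np_g-b_n$ with $a_n>0$ holds in each dimension $n$. In dimension 3 the optimal line is the one through Kobayashi's examples \cite{Kob}:

\begin{THM}[\cite{CCJ}]\label{A}
A nonsingular projective 3-fold of general type with $p_g\geq 21$ has $\Vol\geq \frac43p_g-\frac{10}3$.
\end{THM}

This paper is about the optimal line in dimension 4. The difficult 4-folds are those whose canonical system is composed with a pencil of 3-folds of very small volume. Such 3-folds are the subject of the explicit birational geometry of J. A. Chen and M. Chen \cite{CC2,CC3}. The following bounds are known.

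\begin{THM}\label{B}
Let $F$ be a canonical 3-fold.
\begin{itemize}
\item[(1)] {\rm (\cite{Ch})} If $p_g(F)\geq 2$, then $K_F^3\geq\frac13$.
\item[(2)] {\rm (\cite{BDY2})} If $p_g(F)\geq 1$, then $K_F^3\geq\frac1{30}$, with strict inequality when $\chi(\OO_F)>0$.
\end{itemize}
\end{THM}

We call a canonical 3-fold $F$ \emph{exceptional} if $p_g(F)=1$ and
$$\chi(\OO_F)>0,\qquad \tfrac1{30}<K_F^3<\tfrac1{12},\qquad \lct(F,D)<\tfrac9{10},$$
where $D$ is the unique member of $|K_F|$. Such a 3-fold has a nonzero holomorphic 2-form. We do not know whether one exists.

\begin{thm}\label{main}
Let $V$ be a nonsingular projective 4-fold of general type with $p_g(V)\geq 800$. Then
\begin{equation}\label{line}
\Vol(V)\geq \frac{3113}{38700}\,p_g(V)-\frac{7207}{38700},
\end{equation}
except possibly when $|K_V|$ is composed with a pencil whose very general member has an exceptional canonical model. In that case $\Vol(V)\geq\frac1{30}(p_g(V)-7)$.
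\end{thm}

Neither constant in \eqref{line} can be improved:

\begin{exmp}\label{ex}
Let $k\geq 1$ and let $h(t)$ be a polynomial of degree $630k$ with simple roots. The hypersurfaces
$$y^2=x_4^7+x_3x_5^5+x_1x_3^9+h(t)\,x_1^{28}\quad\text{in }\bP(1,3,4,5,14)$$
are the fibers of a terminal 4-fold $X_k\to\bP^1$ with ample canonical divisor and
$$p_g(X_k)=43k-1,\qquad K_{X_k}^4=\frac{3113}{900}k-\frac4{15}.$$
So equality holds in \eqref{line}. The verification is in \ref{verify}.
\end{exmp}

Thus the optimal slope in dimension 4 lies between $\frac1{30}$ and $\frac{3113}{38700}$, and equals the latter if no exceptional 3-fold exists. We have not been able to exclude exceptional 3-folds, and to this extent Theorem \ref{main} falls short of a complete solution. Theorem \ref{B}(2), which comes from a recent preprint, is needed only for fibers with $\chi>0$.

The slope is not determined by the volume of the fiber alone. A pencil of general hypersurfaces $X_{28}\subset\bP(1,3,4,5,14)$ gives slope at least $\frac1{12}$. Example \ref{ex} does better because the canonical divisor of its fiber is not log canonical. We measure this by an invariant $\Lambda(F,\omega)$ of a canonical $n$-fold $F$ and a nonzero $\omega\in H^0(K_F)$; see Definition \ref{Lambda}.

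\begin{thm}\label{slope}
Let $f:V\to\Gamma$ be a fibration from a nonsingular projective $(n+1)$-fold onto a curve, with general fiber of general type, and let $X\to\Gamma$ be its relative canonical model. Let $\mathcal L\subset f_*\omega_{V/\Gamma}$ be an invertible subsheaf. Let $F$ be a very general fiber of $X$ and $\omega$ the form on $F$ given by $\mathcal L$. Then
$$K_{X/\Gamma}^{n+1}\geq\Lambda(F,\omega)\deg\mathcal L.$$
\end{thm}

Theorem \ref{slope} follows Xiao's method \cite{Xi} in its asymptotic form (cf.\ \cite{BC}); see \cite{CTV} for other slope inequalities in higher dimension. Log canonical thresholds of the fiber already govern the proof of Theorem \ref{A} in \cite{CCJ}, and Xu and Zhuang \cite{XZ} combine thresholds with semipositivity to control Harder--Narasimhan filtrations.

Section 2 proves Theorem \ref{slope}. Section 3 reduces the fibers with $\chi\leq0$ to three baskets, and Section 4 bounds $\Lambda$ for each of them.

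\section{\bf Technical preparation}

\begin{setup}{\bf Notation.}
A \emph{canonical $n$-fold} is a normal projective variety $F$ with canonical singularities and ample $K=K_F$. We write $R_m=H^0(F,mK)$, $R=\bigoplus R_m$, $P_m=\dim R_m$ and $v=K^n$. For a prime divisor $E$ over $F$, let $A(E)$ be its log discrepancy. For $s\in R_m$, let $\ord_Es$ be the coefficient of $E$ in the pull-back of the divisor of $s$. We fix $0\neq\omega\in R_1$ and denote its divisor by $D$.
\end{setup}

\begin{defn}\label{Lambda}
For $0\ne s\in R_m$ with $m>0$, put
$$\lambda(s)=\inf_E\frac{A(E)+\frac1m\ord_Es}{A(E)+\ord_E\omega}\in[0,1].$$
Let $R_m^\lambda\subset R_m$ be the subspace formed by $0$ and the sections with $\lambda(s)\geq\lambda$. With $m$ running through the factorials, put
$$v(\lambda)=\liminf_m\frac{\dim R^\lambda_m}{m^n/n!},\qquad \Lambda(F,\omega)=(n+1)\int_0^1v(\lambda)\,d\lambda .$$
\end{defn}

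Clearly $\lambda(\omega)=1$ and $\Lambda\leq(n+1)v$. For $t>0$, one has $\lambda(s)\geq\frac t{1+t}$ if and only if
\begin{equation}\label{crit}
t\ord_E\omega\leq A(E)+\tfrac{1+t}m\ord_Es\quad\text{for all }E.
\end{equation}

\begin{lem}\label{hsop}
If homogeneous elements $s_0,\dots,s_n\in R$ of positive weight have no common zero, then $\Lambda\geq v\sum\lambda(s_i)$. In particular, with $\ell=\lct(F,D)$,
\begin{equation}\label{lctbound}
\Lambda\geq v\Big(1+\frac{n\ell}{1+\ell}\Big)\geq v.
\end{equation}
\end{lem}

\begin{proof}
After taking powers, all the $s_i$ have the same weight $a$. The ring $\bigoplus_kR_{ak}$ is finite of rank $N=a^nv$ over $\bC[s_0,\dots,s_n]$. Choose homogeneous $e_1,\dots,e_N$ in it which are linearly independent over this polynomial ring. A product $e_js_0^{i_0}\cdots s_n^{i_n}$ of weight $m$ lies in $R_m^\lambda$ as soon as $a\sum i_k\lambda(s_k)\geq m\lambda$.

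Hence $v(\lambda)/v$ is at least the proportion of the simplex $\{u_k\geq0,\ \sum u_k=1\}$ on which $\sum u_k\lambda(s_k)>\lambda$. The integral of this proportion over $\lambda$ is the mean value $\frac1{n+1}\sum\lambda(s_k)$.

For \eqref{lctbound}, take $s_0=\omega$ and note that $\lambda(s)\geq\frac\ell{1+\ell}$ for every $s$, by \eqref{crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slope}]
We use the following semipositivity theorem (\cite{Cam}, \cite[Theorem 1.1]{Fuj}). If $(Y,\Theta)$ is a projective log canonical pair, $g:Y\to\Gamma$ is a fibration and $k(K_Y+\Theta)$ is Cartier, then $g_*\OO_Y(k(K_{Y/\Gamma}+\Theta))$ is nef.

The model $X$ exists by \cite{BCHM}. The bundles $\mathcal E_m=f_*\omega_{V/\Gamma}^{\otimes m}$ are nef, so $K_{X/\Gamma}$ is nef. We may therefore assume $p=\deg\mathcal L>0$. The subsheaf $\mathcal L$ gives an effective divisor $\mathcal D\sim K_{X/\Gamma}-f^*\mathcal L$ on $X$ with $\mathcal D|_F=D$. Fix a log resolution $\mu:Y\to X$ of $(X,\mathcal D)$, and let $g:Y\to\Gamma$ be the induced map.

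Let $\lambda\in(0,1)$ be rational and $t=\lambda/(1-\lambda)$. Write $K_Y+\Delta=\mu^*(K_X+t\mathcal D)$, and let $\Theta$ be obtained from $\Delta$ by truncating its coefficients to $[0,1]$. Take $m$ sufficiently divisible and put $k=(1-\lambda)m$. Then $\mu_*\Theta\leq t\mathcal D$ and
$$k(K_{X/\Gamma}+t\mathcal D)\sim mK_{X/\Gamma}-\lambda m f^*\mathcal L .$$
So the nef bundle $\mathcal G=g_*\OO_Y(k(K_{Y/\Gamma}+\Theta))$ satisfies $\mathcal G\otimes\mathcal L^{\lambda m}\subset\mathcal E_m$.

On the fiber of $Y$ over $F$, a prime divisor $E$ has coefficient $\Delta_E=1-A(E)+t\ord_E\omega$ in $\Delta$. For $s\in R_m^\lambda$, condition \eqref{crit} reads $\ord_Es\geq k(\Delta_E-1)$. Thus $s$ is a section of $k(K_Y+\Theta)$ on this fiber. Since $F$ is very general, $\operatorname{rank}\mathcal G\geq\dim R_m^\lambda$.

It follows that at least $\dim R_m^\lambda$ of the Harder--Narasimhan slopes of $\mathcal E_m$, counted with multiplicity, are $\geq\lambda mp$. All the slopes are nonnegative. So for fixed $N$ and sufficiently divisible $m$,
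$$\deg\mathcal E_m\geq\frac{mp}N\sum_{j=1}^{N-1}\dim R_m^{j/N}.$$
By Riemann--Roch and relative ampleness,
$$\deg\mathcal E_m=K_{X/\Gamma}^{n+1}\,\frac{m^{n+1}}{(n+1)!}+O(m^n).$$
Let $m\to\infty$ and then $N\to\infty$.
\end{proof}

\begin{cor}\label{pencil4}
Let $V$ be a nonsingular projective 4-fold of general type such that $|K_V|$ is composed with a pencil. Let $F$ be the canonical model of a very general member, with the form $\omega$ induced by $H^0(K_V)$. Then
$$\Vol(V)\geq\Lambda(F,\omega)\,(p_g(V)+1)-8K_F^3.$$
\end{cor}

\begin{proof}
After blowing up, there are a fibration $f:V\to\Gamma$ and an invertible subsheaf $\mathcal M\subset f_*\omega_V$ with $h^0(\mathcal M)=p_g$. Apply Theorem \ref{slope} to $\mathcal L=\mathcal M\otimes\omega_\Gamma^{-1}$.

If $\Gamma=\bP^1$, then $\deg\mathcal L=p_g+1$ and $K_X=K_{X/\Gamma}-2F$ is a difference of nef divisors. Siu's inequality \cite[2.2.33]{Laz} gives $\Vol(V)\geq K_{X/\Gamma}^4-8v$.

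If $g(\Gamma)\geq1$, then $K_X$ is nef and $\deg\mathcal M\geq p_g$. As $\Lambda\leq4v$,
$$\Vol(V)=K_{X/\Gamma}^4+4v\deg\omega_\Gamma\geq\Lambda\deg\mathcal M\geq\Lambda(p_g+1)-4v.\qedhere$$
\end{proof}

\begin{setup}\label{pencils}{\bf Pencils on 3-folds.}
We recall the method of \cite[Section 2]{CC2} and \cite[Sections 2, 3]{CC3}. Let $Y$ be a minimal 3-fold of general type with $p_g>0$ and volume $v$. Let $\pi:Y'\to Y$ be a resolution with a fibration onto a curve, and let $S$ be a general fiber. Assume that $mK_{Y'}$ is linearly equivalent to a sum of $\theta$ general fibers and an effective divisor, where $\theta/m\geq\vartheta>0$. We abbreviate this to $K\geq\vartheta S$.

Put $H=\pi^*K_Y|_S$, and let $K_0$ be the pull-back to $S$ of the canonical divisor of its minimal model. We call $S$ a \emph{$(1,2)$ surface} if $K_0^2=1$ and $p_g(S)=2$.

\begin{itemize}
\item[(P1)] One has $v\geq\vartheta H^2$, and $H-\frac\vartheta{1+\vartheta}K_0$ is pseudo-effective \cite[Lemma 2.1]{CC3}. In particular $v\geq\frac8{75}>\frac1{12}$ if $K\geq\frac23S$.

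\item[(P2)] A moving curve $C$ on $S$ has $K_0\cdot C\geq2$, unless $S$ is a $(1,2)$ surface and $C$ belongs to its canonical pencil. This is \cite[Lemma 2.4]{CC3} together with the Hodge index theorem.

\item[(P3)] For the canonical pencil of a $(1,2)$ surface, $H\cdot C\geq\frac12$ if $K\geq\frac12S$, and $H\cdot C\geq\frac13$ if $K\geq\frac13S$. These are the first two entries of \cite[Table A3]{CC3}. They come from iterating \cite[Theorem 2.11]{CC2}, which involves $m$ and $\theta$ only through $\theta/m$.
\end{itemize}
Combining these statements, we get:
\begin{itemize}
\item[(P4)] If $K\geq\frac13S$, then $H\cdot C\geq\frac13$ for every moving curve $C$ on $S$. If $K\geq\frac12S$ and $S$ is a $(1,2)$ surface, then $v\geq\frac12\cdot\frac13\cdot\frac12=\frac1{12}$.
\end{itemize}

Let $d_m$ be the dimension of the restriction of $R_m$ to $S$. Let $M_m$ be the moving part of this restricted system, which we may assume free. Then $mH\geq M_m$. Since $p_g(S)>0$, Clifford's theorem gives:
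\begin{itemize}
\item[(P5)] If $d_m\geq2$, then either $M_m^2\geq2(d_m-2)>0$, or $M_m\equiv aC$ for a moving curve $C$ and some $a\geq d_m-1$.
\end{itemize}
\end{setup}

\begin{setup}{\bf Riemann--Roch.}
Let $Y$ be a $\bQ$-factorial terminal minimal 3-fold of general type with basket $\{(b,r)\}$, and put $\chi=\chi(\OO_Y)$. A bar denotes the residue modulo $r$. Reid's formula \cite{YPG} gives
\begin{align}
P_2&=\frac v2-3\chi+\sum\frac{b(r-b)}{2r},\label{RR2}\\
P_{m+1}-P_m&=\frac{m^2v}2-2\chi+\sum\frac{\overline{mb}\,(r-\overline{mb})}{2r}\qquad(m\geq2).\label{RRm}
\end{align}
Let $T$ be a Weil divisor, and for each point of the basket let $iK$ be the local class of $T$ there. Then
\begin{equation}\label{cong}
K^2\cdot T\equiv\sum\frac{b^2i}r,\qquad K\cdot T^2\equiv\sum\frac{b^2i^2}r\pmod\bZ .
\end{equation}
This follows from \cite[10.2]{YPG}; see \cite[(2.3)]{BDY1}.
\end{setup}

\section{\bf General type 3-folds with $\chi\leq0$ and small volume}

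In this section $F$ is a canonical 3-fold with
$$p_g>0,\qquad\chi\leq0,\qquad v<\tfrac1{12},$$
and $Y\to F$ is a $\bQ$-factorial terminal minimal model.

\begin{lem}\label{small}
One has $P_2=1$ and $P_5\leq9$.
\end{lem}

\begin{proof}
Suppose $P_2\geq2$. A pencil in $|2K|$ gives $K\geq\frac12S$, and $S$ is not a $(1,2)$ surface by (P4). By \eqref{RRm}, $P_3\geq3$. If $d_3=1$, then $K\geq\frac23S$, contrary to (P1). Otherwise $3H\geq C$ for a moving curve $C$, and (P1), (P2) give $v\geq\frac12\cdot\frac13\cdot\frac23=\frac19$. Hence $P_2=1$.

Suppose $P_5\geq10$, and let $M$ be the free moving part of $|5K|$ on a resolution.
\begin{itemize}
\item If $|M|$ is generically finite, Clifford's theorem on the intersection of two general members gives $M^3\geq2(P_5-3)$. So $v\geq\frac{14}{125}$.
\item If the image of $|M|$ is a surface, it has degree at least 8. Then \cite[(2.1), (2.2)]{CC2} apply with $m_0=5$, $p=1$ and $\beta=\frac85$. They give $v\geq\frac8{25}\cdot\frac{16}{53}$.
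\item If the image is a curve, then $K\geq\frac95S$.
\end{itemize}
In each case $v>\frac1{12}$, a contradiction.
\end{proof}

\begin{lem}\label{22t}
The basket is not $\{(1,2),(1,2),(1,t)\}$.
\end{lem}

\begin{proof}
Suppose it is. By Lemma \ref{small} and \eqref{RR2}, $\chi=0$ and $v=1/t$, so $t\geq13$. By \eqref{RRm}, $P_3=2$, $P_4=4$ and $P_6=9$. We apply \ref{pencils} to $|3K|$. By (P1) its moving part is a single fiber $S$. Write $3K\sim\bar S+Z$ on $Y$, where $\bar S$ is the image of $S$ and $Z$ is the fixed part. Define $s$ and $\epsilon$ by
$$K^2\cdot\bar S=\frac st,\qquad K\cdot\bar S^2=\frac{s^2}t-\epsilon .$$
Then $0<s\leq3$. The Hodge index theorem and the mobility of $\bar S$ give $0\leq\epsilon\leq s^2/t$.

Let $i$ be the local class of $\bar S$ at $(1,t)$. By the first congruence in \eqref{cong}, $i=s+\frac{ht}2$ for an integer $h$ with the parity of the sum of the other two local classes. The second congruence then reads
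$$-\epsilon\equiv \frac h2+sh+\frac{h^2t}4\pmod\bZ .$$
So either $s\in\bZ$ and $\epsilon\in\frac12\bZ$, or $s\in\frac12+\bZ$ and $\epsilon\geq\frac14$. This rules out $s=\frac12,\frac32$, and forces $\epsilon=0$ for $s=1,2$.

Cut $\bar S$ by a general member of a large free multiple of $K$, and compare the arithmetic genus of the resulting curve with that of its normalization. This gives
\begin{equation}\label{kappa}
H\cdot K_0\leq H\cdot K_S\leq K\cdot(K+\bar S)\cdot\bar S=\frac{s+s^2}t-\epsilon .
\end{equation}
As $H\cdot K_0\geq\frac14$ by (P1), we have $s\neq1$. Three cases remain.

\medskip
{\bf Case 1.} $s=3$. Then $Z$ is contracted on $F$, so $d_6=P_6-P_3=7$. By (P4) and (P5), $H^2\geq\min\{\frac{10}{36},\frac13\}$. But $H^2=\frac3t<\frac14$.

\medskip
{\bf Case 2.} $s=\frac52$. Then $K^2\cdot Z=\frac1{2t}$, the least positive value allowed by \eqref{cong}. So the image of $Z$ on $F$ is a prime divisor, necessarily a component of $D$. Therefore $d_6\geq P_6-P_4=5$. By (P5) and the Hodge index theorem, $K_0\cdot M_6\geq3$, so $H\cdot K_0\geq\frac12$. But \eqref{kappa} gives $H\cdot K_0\leq\frac{35}{52}-\frac14<\frac12$.

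\medskip
{\bf Case 3.} $s=2$. By \eqref{kappa}, $K_0\cdot M_4\leq\frac{24}{13}<2$. Hence $d_4\leq2$ by (P5), and $|4K-\bar S|$ has a nonzero moving part $\bar S'$. Since $\epsilon=0$, the Hodge index theorem shows that $K\cdot(\bar S-2K)\cdot T=0$ for every divisor $T$. Thus
$$K\cdot\bar S\cdot\bar S'=2K^2\cdot\bar S'\leq\tfrac4t<\tfrac13 .$$
By (P4), $|\bar S'|$ cuts no moving curve on $S$. So it is composed with the same pencil, and $K\geq\frac12S$. By (P4) again, $S$ is not a $(1,2)$ surface. Now (P2) gives $d_4=1$, whence $K\geq\frac34S$. This contradicts (P1).
\end{proof}

\begin{prop}\label{three}
One has $\chi=0$ and $p_g=P_2=1$, and the basket is one of
$$B_{30}=\{(1,2),(1,3),(1,5)\},\quad B_{20}=\{(1,4),(2,5)\},\quad B_{14}=\{(1,2),(2,7)\}.$$
For $B_I$, the volume is $1/I$ and $D$ is a prime divisor on $F$.
\end{prop}

\begin{proof}
By Lemma \ref{small} and \eqref{RR2}, $\chi=0$ and $v=2-\sum b(r-b)/r$. The only points with $b(r-b)/r<2$ are $(1,r)$, $(2,r)$, $(3,7)$ and $(3,8)$. The condition $0<v<\frac1{12}$ leaves the three baskets above, the baskets of Lemma \ref{22t}, and
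$$\{(2,r)\}\ \ (r>48),\qquad\{(1,r),(1,r')\}\ \ (r,r'>12).$$
For the last two, \eqref{RRm} gives $P_{m+1}-P_m=m$ for $m=2,3,4$. So $P_5=10$, contrary to Lemma \ref{small}.

By \eqref{cong}, each component $T$ of $D$ has $K^2\cdot T\geq1/I=K^2\cdot D$. Hence $D$ is prime.
\end{proof}

The next lemma lets us work on $F$ itself. Its second step adapts an argument of Kawakita \cite{Kwk}.

\begin{lem}\label{quot}
The non-Gorenstein points of $F$ are terminal cyclic quotient singularities, one for each point of the basket.
\end{lem}

\begin{proof}
The indices in the basket are pairwise coprime. A non-Gorenstein terminal point which is not a quotient singularity contributes at least two points to the basket, with indices that are not coprime \cite[6.4]{YPG}. So the statement holds on $Y$. A prime divisor $T$ contracted on $F$ has $K^2\cdot T=0$, and is therefore Cartier at the quotient points by \eqref{cong}.

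Run a minimal model program over $F$ for $K$ plus a small multiple of the sum of the contracted divisors. It consists of flops and crepant divisorial contractions, and ends with a small morphism to $F$. Let $g:Y_j\to W$ be one of the contractions involved. We show that its exceptional locus misses the quotient points. Then $K_W$ is Cartier near the image of that locus by the base point free theorem. So, by induction, we may assume that $K_{Y_j}$ is Cartier away from the quotient points.

Suppose first that the fibers of $g$ have dimension at most one, and that a contracted curve $C$ contains a quotient point $P$. Since $R^1g_*\OO=0$, the curve $C$ is smooth. Each quotient point of index $r$ contributes an element of $\frac1r\bZ/\bZ$ to $K\cdot C=0$, namely the monodromy of the index one cover along $C$. By coprimality all these contributions vanish. So the germ $(C,P)$ lifts to the cover $\bC^3$. But an invariant function vanishing at $0\in\bC^3$ vanishes there to order at least 2. This contradicts the smoothness of $C$.

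Suppose next that $g$ contracts a divisor $T$ to a point $Q$. By relative vanishing, $e(m)=\chi(mK)-\chi(mK-T)$ is the length of $g_*\OO(mK)/g_*\OO(mK-T)$. This length is 1 if $mK_W$ is Cartier at $Q$, and 0 otherwise. As $T$ is Cartier at the quotient points, we can write $T\sim T_1-T_2$ with $T_1,T_2$ effective and disjoint from these points. Since $K$ is Cartier along $T_1$ and $T_2$, comparing both terms of $e(m)$ with $\chi(mK-T_1)$ shows that $e(m)$ is a polynomial in $m$. Hence $e(m)=1$ for all $m$. So $K_W$ is Cartier at $Q$, and $T$ contains no quotient point.
\end{proof}

That $F$ is a hypersurface when $v=\frac1{30}$ is shown in \cite{BDY2}. We give a short proof for our case, with the extra information that we need.

\begin{lem}\label{X28}
For the basket $B_{30}$,
$$R=\bC[x_1,x_3,x_4,x_5,y]/(y^2-G(x_1,x_3,x_4,x_5)),$$
where $x_1=\omega$ and $x_i,y$ have weights $i,14$. The polynomial $G$ contains $x_4^7$, $x_3x_5^5$, and at least one of $x_1x_3^9$, $x_3^8x_4$.
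\end{lem}

\begin{proof}
We have $P_3=2$, $P_4=3$ and $P_5=4$. Choose $x_i\in R_i\setminus\omega R_{i-1}$ for $i=3,4,5$. As $D$ is prime, $|3K_F|$ has no fixed part, and by (P1) its general member is a single fiber $S$. So $H^2=\frac1{10}$ and $d_5=P_5-P_2=3$. If $M_5$ were composed with a pencil, (P4) would give $H^2\geq\frac2{15}$. Hence $x_1,x_3,x_4,x_5$ are algebraically independent.

The fraction field of $R$ has degree $N\geq2$ over $\bC(x_1,x_3,x_4,x_5)$, because $F$ is irrational. The integral closure of $\bC[x_1,x_3,x_4,x_5]$ in $R$ has volume $N/60$. This is at most $\frac1{30}$, and strictly less if the $x_i$ have a common zero, since $K$ is ample. So $N=2$ and $R$ is finite over the polynomial ring. Being normal, $R$ is obtained by adjoining a square root $y$. The Hilbert series of $R$ is that of a general $X_{28}\subset\bP(1,3,4,5,14)$ \cite{IF}, so $y$ has weight 14.

By Lemma \ref{quot}, $F$ has no point of index 4, so $x_4^7$ occurs in $G$. The coordinate points of $x_3$ and $x_5$ lie on $F$, and by the same lemma the affine cone is smooth over them. This forces the other monomials.
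\end{proof}

\section{\bf Singularities of the canonical divisor}

We keep the assumptions of Section 3 and put $\ell=\lct(F,D)$.

\begin{setup}{\bf Multiplier sheaves.}
For rational $c\in(0,1)$, let $\mathcal I_c(m)\subset\OO_F(mK)$ consist of the local sections $s$ with
$$A(E)+\ord_Es>c\ord_E\omega\quad\text{for all }E.$$
Let $\mathcal Q_c(m)$ be the quotient sheaf and $q_c(m)=h^0(\mathcal Q_c(m))$. The sheaf $\mathcal Q_c(m)$ is supported on the non-klt locus $Z_c$ of $(F,cD)$. Since $D$ is prime, $\dim Z_c\leq1$.

For $m\geq2$, the sheaves $\mathcal I_c(m)$ and $\OO_F(mK)$ have no higher cohomology by Kawamata--Viehweg vanishing. So $q_c(m)=\chi(\mathcal Q_c(m))$, and $R_m\to H^0(\mathcal Q_c(m))$ is onto. This map kills $\omega R_{m-1}$, whence
\begin{equation}\label{q}
q_c(2)=0,\qquad q_c(m)\leq P_m-P_{m-1}.
\end{equation}

For a curve $W\subset Z_c$, let $l_W$ be the length of $\mathcal Q_c(m)$ at its generic point, and put $\delta_c=\sum_W l_W\,K\cdot W$. Riemann--Roch on the normalizations of these curves gives, for $m\geq2$,
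\begin{equation}\label{quasi}
q_c(m)=\delta_c\,m+\sum_P\psi_P(m).
\end{equation}
Here $P$ runs over the quotient points, and $\psi_P$ is periodic modulo the index of $P$.

At a point of type $(b,r)$, the functions on the cover $\bC^3$ are graded by $\bZ/r$ in such a way that sections of $mK$ are functions of degree $m$. The coordinates have degrees $b^{-1},-b^{-1},-1$. The stalk of $\mathcal I_c(m)$ is the part of degree $m$ of the multiplier ideal $\mathcal J_c$ of the pull-back of $cD$.
\end{setup}

\begin{lem}\label{nocurve}
Let the basket be $B_{20}$ or $B_{14}$, and let $c<\frac5{13}$. Then no curve in $Z_c$ passes through a quotient point.
\end{lem}

\begin{proof}
We first show that $\delta_{c'}\leq8/I$ for every $c'<1$. Write $q=q_{c'}$.

For $B_{14}$, \eqref{RRm} gives $P_9-P_8=3$ and $P_{10}-P_9=4$. By \eqref{q} and \eqref{quasi},
$$14\delta_{c'}=q(9)+q(10)-q(2)-q(3)\leq7.$$
For $B_{20}$, the values of $P_m-P_{m-1}$ for $m=3,\dots,10$ are $1,1,1,1,2,2,2,3$, and
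$$20\delta_{c'}=\sum_{m=7}^{10}q(m)-\sum_{m=2}^5q(m).$$
This is at most 8 if $q(3)>0$. If $q(3)=0$, then $R_3R_4\subset H^0(\mathcal I_{c'}(7))$. As $D$ is prime, $R_3R_4\not\subset\omega R_6$. So $q(7)\leq1$, and the sum is again at most 8.

Now let $W\subset Z_c$ be a curve through a quotient point. That point is an isolated singularity, so $F$ is smooth at a general point of $W$. On a general transversal surface, $D$ cuts a curve germ $\phi=0$ with threshold below $\frac5{13}$. The threshold of a plane curve germ is the infimum of the bounds given by weights on all coordinate systems \cite[Theorem 6.40]{KSC}. So there are coordinates $x,z$ with weights $\alpha$ and $1-\alpha$, where $\alpha\leq\frac12$, for which $\phi$ has order greater than $\frac{13}5$.

For $c'$ close to 1, every element of the multiplier ideal of $c'\cdot(\phi=0)$ then has order greater than $\frac85$. At least nine monomials have order at most $\frac85$: they are $1,x,x^2,x^3,z,xz,x^2z$, together with
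$$x^4,\ x^3z\ \ (\alpha\leq\tfrac15),\qquad x^4,\ z^2\ \ (\tfrac15\leq\alpha\leq\tfrac25),\qquad z^2,\ xz^2\ \ (\tfrac25\leq\alpha).$$
Hence $l_W\geq9$ for this $c'$. Since $K\cdot W\geq1/I$, this contradicts $\delta_{c'}\leq8/I$.
\end{proof}

\begin{thm}\label{2014}
For $B_{20}$ one has $\ell\geq\frac{10}{39}$ and $\Lambda\geq\frac{79}{980}$. For $B_{14}$ one has $\ell\geq\frac5{78}$ and $\Lambda\geq\frac7{83}$.
\end{thm}

\begin{proof}
The bounds for $\Lambda$ follow from those for $\ell$ by \eqref{lctbound}. Suppose that $\ell$ is smaller than stated. Let $W\subset D$ be a minimal log canonical center of $(F,\ell D)$. It is a point or a smooth curve.

Assume that $2K$ is Cartier along $W$. By tie breaking, there is a boundary $\Delta\sim_\bQ cK$ with $c<1$ such that $(F,\Delta)$ is log canonical with $W$ as its only center. By vanishing, $R_2\to H^0(W,2K|_W)$ is onto. The target is nonzero: if $W$ is a curve, subadjunction \cite{Ka1} gives $2K\cdot W>\max\{0,2g(W)-2\}$. But $R_2=\bC\omega^2$ vanishes on $W$, a contradiction.

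So $W$ contains a quotient point $P$ of index $r\in\{4,5,7\}$. By Lemma \ref{nocurve}, $W=P$, and $P$ is an isolated point of $Z_c$ for $\ell\leq c<\frac5{13}$. Work on the cover $\bC^3$ at $P$. By \eqref{q}, the ideal $\mathcal J_c$ contains every function of degree 2. For $B_{20}$, it also has codimension at most one in degree 3.

Let $\nu$ be a valuation centered at the origin which computes $\ell$, scaled to have log discrepancy 1. Then $\nu>c/\ell-1$ on $\mathcal J_c$, while the values of $\nu$ on any system of coordinates have sum at most 1. We can choose $c<\frac5{13}$ with $c/\ell>\frac32$ for $B_{20}$, and with $c/\ell>6$ for $B_{14}$.
\begin{itemize}
\item If $r=5$, the coordinates $x,y,z$ have degrees $2,3,4$. Then $x,yz\in\mathcal J_c$, so $\nu(xyz)>1$.
\item If $r=4$, they have degrees $1,3,3$. After a linear change of $y,z$ we have $x^2,y^2,z\in\mathcal J_c$. So $\nu(xyz)>\frac14+\frac14+\frac12=1$.
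\item If $r=7$, the coordinate $z$ of degree $-1$ satisfies $z^5\in\mathcal J_c$, so $\nu(z)>1$.
\end{itemize}
Each case is impossible.
\end{proof}

For $B_{30}$ we need an exact estimate, which reduces to plane curves.

\begin{lem}\label{plane}
Let $\phi(x,z)$ be a linear combination of
$$z^2,\ x^2z,\ x^4;\qquad xz^3,\ x^3z^2,\ x^5z,\ x^7;\qquad z^5,\ x^2z^4,$$
in which $x^7$ and $z^5$ occur. Let $(\theta,c_1,c_2)$ be one of
$$(\tfrac{12}{35},0,0),\qquad(\tfrac{37}{90},\tfrac{43}{90},0),\qquad(\tfrac{47}{112},0,\tfrac{43}{112}).$$
Then every divisorial valuation $\nu$ whose center contains the origin satisfies
$$\theta\,\nu(\phi)\leq A(\nu)+c_1\nu(x)+c_2\nu(z).$$
\end{lem}

\begin{proof}
Note that $\frac13<\theta<\frac37$ and $\theta=\frac{1+c_1}7+\frac{1+c_2}5$.

Call coordinates \emph{good} if no edge polynomial of the Newton polygon of $\phi$ has a nonzero root of multiplicity greater than 2. In good coordinates, take a toric resolution of the Newton polygon. Since $2\theta<1$, inversion of adjunction shows that the toric boundary plus $\theta$ times the remaining part of $\phi=0$ is log canonical near the fiber over the origin. Hence
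\begin{equation}\label{toric}
A(\nu)-\theta\nu(\phi)\geq\alpha+\beta-\theta\,w(\phi),
\end{equation}
where $\alpha,\beta$ are the values of $\nu$ on the coordinates and $w$ is the monomial valuation with these weights.

If $x,z$ are good, the lemma follows from \eqref{toric}, because
$$\theta\,w(\phi)\leq\theta\min\{7\alpha,5\beta\}\leq(1+c_1)\alpha+(1+c_2)\beta .$$

Suppose they are not good. A polynomial with a nonzero triple root has at least four terms, and our nine exponents lie on three parallel lines. So the offending edge consists of the four middle monomials, and the first three do not occur. Thus
$$\phi=e\,x(z-ax^2)^3+e'z^4(z+\gamma x^2),\qquad a,e,e'\neq0 .$$
Put $u=z-ax^2$. In the coordinates $x,u$, the vertices of the Newton polygon are $u^5$, $xu^3$, and one of $x^{10}$, $x^8u$. The edge polynomials are binomials, so these coordinates are good. Let $\alpha=\nu(x)$ and $\beta=\nu(u)$.

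If $\beta\leq2\alpha$, then $\theta w(\phi)\leq\frac37(\alpha+3\beta)\leq\alpha+\beta$, and we are done. If $\beta\geq2\alpha$, then $\nu(z)\geq2\alpha$ and $w(\phi)\leq\min\{\alpha+3\beta,\,8\alpha+\beta\}$. Take the convex combination of these two bounds in which $\beta$ has coefficient $1/\theta$. It gives
$$\theta\,w(\phi)\leq\tfrac12(23\theta-7)\,\alpha+\beta .$$
In each of the three cases $\frac12(23\theta-7)\leq1+c_1+2c_2$, and \eqref{toric} finishes the proof.
\end{proof}

\begin{thm}\label{30}
For $B_{30}$ one has $\Lambda\geq\frac{3113}{38700}$.
\end{thm}

\begin{proof}
We use Lemma \ref{X28}. Let $Q_i$ be the coordinate point of $x_i$ and put $G_0=G|_{x_1=0}$. Then $G_0$ is nonzero at $Q_4$ and vanishes to first order at $Q_5$. A repeated factor of $G_0$ would therefore vanish at neither point, and its weight would be divisible by 20. So $G_0$ is reduced, and the affine cone over $D$ is singular along finitely many rays at most.

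It follows that $Z_c$ is finite for all $c<1$, and that it misses $Q_5$. By \eqref{q}, it also misses every point at which $2K$ is Cartier. Hence $(F,D)$ is log canonical away from $Q_3$.

We claim that \eqref{crit} holds for
$$(s,t)=(x_3,\tfrac{59}{70}),\quad(x_4,\tfrac{41}{45}),\quad(x_5,\tfrac{103}{112}).$$
As $t<1$, it is enough to check this on the cover $x_3=1$ near $Q_3$. If $x_3^8x_4$ occurs in $G$, then $D$ is smooth there and the claim is clear. Otherwise $x_1x_3^9$ occurs. Then $x=x_4$, $z=x_5$ and $y$ are local coordinates, and $\omega$ is a unit times $y^2-\phi$, where $\phi=G_0(1,x,z)$. Listing the monomials of weight 28 shows that $\phi$ is as in Lemma \ref{plane}.

The three values of $t$ are $\theta+\frac12$ for the three triples of that lemma. Also $c_1=\frac{1+t}4$ in the second case, and $c_2=\frac{1+t}5$ in the third. For $0<\theta'<\theta$, the lemma shows that $|x|^{2c_1}|z|^{2c_2}|\phi|^{-2\theta'}$ is integrable near the origin. With $t'=\theta'+\frac12$, rescaling $y$ gives
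$$\int_{y\in\bC}|y^2-\phi|^{-2t'}=\text{const}\cdot|\phi|^{-2\theta'},$$
and the constant is finite because $\frac12<t'<1$. So $|x|^{2c_1}|z|^{2c_2}|y^2-\phi|^{-2t'}$ is locally integrable. Letting $t'\to t$, we obtain
$$t\,\nu(\omega)\leq A(\nu)+c_1\nu(x_4)+c_2\nu(x_5)$$
for all divisorial valuations $\nu$ whose center contains the origin. This proves the claim.

Thus $\lambda(x_3)\geq\frac{59}{129}$, $\lambda(x_4)\geq\frac{41}{86}$ and $\lambda(x_5)\geq\frac{103}{215}$. By Lemma \ref{hsop},
$$\Lambda\geq\frac1{30}\Big(1+\frac{59}{129}+\frac{41}{86}+\frac{103}{215}\Big)=\frac{3113}{38700}.\qedhere$$
\end{proof}

\section{\bf The Noether inequality}

We first treat the 4-folds without a canonical pencil.

\begin{prop}\label{nonpencil}
Let $V$ be a nonsingular projective 4-fold of general type with $p_g\geq22$. If $|K_V|$ is not composed with a pencil, then $\Vol(V)\geq\frac1{12}(2p_g-7)$.
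\end{prop}

\begin{proof}
We may assume that the moving part of $|K_V|$ is free and that there is a morphism $\pi$ from $V$ to a minimal model. A general member $S$ of the moving part is a nonsingular irreducible 3-fold of general type with $p_g(S)\geq p_g-1$.

The divisor $K_V+S$ is $\bQ$-linearly equivalent to an ample divisor plus an effective one not containing $S$. By Kawamata's extension theorem \cite[Theorem A]{Ka2}, the map $H^0(m(K_V+S))\to H^0(mK_S)$ is therefore onto for $m\geq2$. As $2K_V\geq K_V+S$, we get
$$\Vol(V)\geq(\pi^*K)^3\cdot S\geq\tfrac18\Vol(S).$$
Now apply Theorem \ref{A} to $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $N=p_g+1\geq801$. The right side of \eqref{line} equals $\frac{3113}{38700}N-\frac4{15}$. By Proposition \ref{nonpencil}, we may assume that $|K_V|$ is composed with a pencil. Corollary \ref{pencil4} then gives
$$\Vol(V)\geq\Lambda N-8v\geq v(N-8).$$
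If $F$ is exceptional, this is the second assertion of the theorem. Assume it is not.

\medskip
{\bf Case 1.} $v\geq\frac1{12}$. Then $\Vol(V)\geq\frac1{12}(N-8)$, which implies \eqref{line} for $N\geq139$.

\medskip
{\bf Case 2.} $v<\frac1{12}$ and $\chi(\OO_F)>0$. By Theorem \ref{B}, $p_g(F)=1$ and $v>\frac1{30}$. As $F$ is not exceptional, $\ell\geq\frac9{10}$, and \eqref{lctbound} gives $\Lambda\geq\frac{46}{19}v$. So $\Vol(V)\geq\frac{46}{570}N-\frac4{15}$, and $\frac{46}{570}>\frac{3113}{38700}$.

\medskip
{\bf Case 3.} $v<\frac1{12}$ and $\chi(\OO_F)\leq0$. By Proposition \ref{three} and Theorems \ref{2014} and \ref{30}, $\Vol(V)$ is at least one of
$$\frac{3113}{38700}N-\frac4{15},\qquad\frac{79}{980}N-\frac25,\qquad\frac7{83}N-\frac47 .$$
For $N\geq801$ the first of these numbers is the smallest.
\end{proof}

\begin{setup}\label{verify}{\bf Verification of Example \ref{ex}.}
Consider the toric $\bP(1,3,4,5,14)$-bundle over $\bP^1$ with the following coordinates and bidegrees:
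$$\begin{array}{ccccccc}
t_0&t_1&x_1&x_3&x_4&x_5&y\\ \hline
1&1&-43k&-59k&-82k&-103k&-287k\\
0&0&1&3&4&5&14
\end{array}$$
With $h$ homogenized, the equation has bidegree $(-574k,28)$. Let $X_k$ be its zero locus.

The partial derivatives in $y,x_4,x_5,x_3$ vanish only where $y=x_4=x_5=x_1x_3=0$. There the remaining derivatives vanish only if $x_1=x_3=0$, because $h$ has simple roots. So $X_k$ is quasi-smooth. Its singular locus consists of three disjoint sections, of transversal types $\frac12(1,1,1)$, $\frac13(1,2,2)$ and $\frac15(1,4,4)$. Hence $X_k$ is terminal.

Let $F$ and $\xi$ be the classes of bidegrees $(1,0)$ and $(0,1)$. Since $43+59+82+103=287$, adjunction gives $K=\xi-2F$. This class is ample, because $43,\frac{59}3,\frac{82}4,\frac{103}5,\frac{287}{14}$ all exceed 2. Its sections are the products of $x_1$ with the binary forms of degree $43k-2$, so $p_g=43k-1$.

Finally, $\xi^3\cdot F=\frac1{30}$, and $x_1,x_3,x_4,x_5$ have no common zero on $X_k$. Therefore
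$$\xi^4=\frac k{30}\Big(43+\frac{59}3+\frac{82}4+\frac{103}5\Big)=\frac{3113}{900}k,\qquad K^4=\xi^4-\frac8{30}.$$
\end{setup}

We expect that the exception in Theorem \ref{main} is unnecessary. By Corollary \ref{pencil4}, the following statement would remove it as far as the slope is concerned.

\begin{conj}
Every canonical 3-fold $F$ and every nonzero $\omega\in H^0(K_F)$ satisfy $\Lambda(F,\omega)\geq\frac{3113}{38700}$.
\end{conj}

A negative answer to the next question would make \eqref{line} unconditional for $p_g\geq800$.

\begin{op}
Is there a 3-fold of general type with $p_g=1$, $\chi(\OO)>0$ and volume less than $\frac1{12}$?
\end{op}

\end{document}
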